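\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}

\title[Least height with prescribed vanishing]
{The exact order of the least height of integer polynomials with prescribed vanishing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to absolute constant factors, the logarithm of the least
norm on the unit circle of an integer polynomial of degree at most $N$ with
an $r$-fold zero at $1$. For all $1\le r\le N$ it is of order
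\[
\log(r+1)+\frac{r^2}{N}\,\frac{\log(16N/r)}{\log\log(16N/r)} .
\]
We apply this to multiple zeros of polynomials of given height, and to the
weighted capacity of the circle.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\T$ be the unit circle. For a polynomial $P$, put $\|P\|:=\max_{\T}|P|$
and let $H(P)$ be the largest modulus of its coefficients, so that
\begin{equation}\label{norms}
H(P)\le\|P\|\le(1+\deg P)H(P).
\end{equation}
For integers $1\le r\le N$, let $\V(N,r)$ be the set of nonzero $P\in\Z[z]$
of degree at most $N$ that are divisible by $(z-1)^r$. We ask how small a
member of $\V(N,r)$ can be. This is the simplest case of the construction of
auxiliary polynomials, and it goes back to Bloch and P\'olya \cite{BP}. The
classical bounds are
\begin{equation}\label{classical}
\min_{\V(N,r)}\log\|P\|\gg\frac{r^2}{N},\qquad
\min_{\V(N,r)}\log H(P)\ll\frac{r^2}{N}\log\frac{2N}{r}.
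\end{equation}
The first follows from the Erd\H os--Tur\'an inequality \cite{ET}, and the
second from Siegel's lemma, see Bombieri and Vaaler \cite{BV2}. Amoroso
\cite{Am} sharpened these estimates, but to our knowledge the published
bounds have remained of these two orders.

Siegel's lemma depends on the height of the space of multiples of a fixed
polynomial. The growth of this height is governed by the energy problem on
$\T$ with a weight $\prod|z-z_j|^{\lambda_j}$. Pritsker \cite{Pr} gave the
solution of that energy problem and pointed to these heights as its
motivation. Here we settle the underlying arithmetic question up to constant
factors. Neither bound in \eqref{classical} has the correct order. Set
\[
\Theta(x):=\frac{\log 16x}{\log\log 16x},\qquad x\ge1 .
\]
This function is increasing, and
\begin{equation}\label{slow}
\Theta(xy)\le(1+\log y)\,\Theta(x),\qquad x,y\ge1 .
\end{equation}

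\begin{theorem}\label{main}
There are absolute constants $c,C>0$ such that for all $1\le r\le N$:

\textup{(i)} some $P\in\V(N,r)$ satisfies
$\log H(P)\le C\dfrac{r^2}{N}\,\Theta(N/r)$;

\textup{(ii)} every $P\in\V(N,r)$ satisfies
$\log\|P\|\ge c\,\dfrac{r^2}{N}\,\Theta(N/r)$.
\end{theorem}

\begin{corollary}\label{exact}
Uniformly for $1\le r\le N$,
\[
\min_{\V(N,r)}\log\|P\|\asymp\log(r+1)+\frac{r^2}{N}\,\Theta(N/r).
\]
If $r\ge C\sqrt{N\log\log16N}$ with a large absolute $C$, then
\[
\min_{\V(N,r)}\log H(P)\asymp\frac{r^2}{N}\,\Theta(N/r).
\]
\end{corollary}

The function $\Theta$ arises as a capacity. The logarithmic energy of Galois
invariant charges at roots of unity is a Dirichlet form on the divisibility
graph of $\{1,\dots,Y\}$, and the vertex $1$ has capacity of order
$\log Y/\log\log Y$. Part (i) follows quickly. The main difficulty is in
(ii), where $P$ may have noncyclotomic factors of very high multiplicity. We
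show that a counterexample would produce, by repeatedly passing to $p$th
powers and $p$th roots of its zeros, algebraic numbers whose heights are too
small for their resultants with cyclotomic polynomials.

Several ingredients come from earlier work. The relevance of zeros at other
roots of unity is known from \cite{BV2,Am,BM}. Markov chains with von
Mangoldt weights were applied to primitive sets in \cite{ABL}. Our
regularized energy is a variant of that of Favre and Rivera-Letelier
\cite{FRL}. Prime powers of conjugates are used by Dobrowolski \cite{Do}, and
interpolation determinants by Mignotte and Waldschmidt \cite{MW}. The way we
combine many primes is modelled on Soundararajan's argument against escape of
mass \cite{So}.

\section{Applications}

Let $r(N,H)$ be the largest order of vanishing at $1$ of a nonzero
$P\in\Z[z]$ with $\deg P\le N$ and $H(P)\le H$.

\begin{corollary}\label{mult}
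For $N+1\le H\le e^N$ we have
\[
r(N,H)\asymp\sqrt{\frac{N\log H}{\Theta(N/\log H)}} .
\]
Moreover, $r(N,1)\gg\sqrt{N/\Theta(N)}$.
\end{corollary}

For $H=1$ the pigeonhole principle gives $r(N,1)\gg\sqrt{N/\log N}$, and
Borwein, Erd\'elyi and K\'os \cite{BEK} proved $r(N,1)\ll\sqrt N$. We do not
determine the order of $r(N,1)$.

We now return to the energy problem. For a continuous weight $w\ge0$ on $\T$,
$w\not\equiv0$, let $\capa(\T,w):=e^{-V_w}$, where $V_w$ is the minimum of
\[
\iint\log\frac1{|z-\zeta|\,w(z)w(\zeta)}\,d\mu(z)\,d\mu(\zeta)
\]
over probability measures on $\T$, see \cite{ST,Pr}.

\begin{theorem}\label{cap}
For rational $\vartheta\in(0,1]$, let $w$ range over the weights $|G|^{1/n}$
with $\vartheta n\in\Z$ and $G\in\V(n,\vartheta n)$. Then
$\inf_w\log\capa(\T,w)\asymp\vartheta^2\,\Theta(1/\vartheta)$.
\end{theorem}

\section{Proofs}

The letter $p$ denotes a prime, $\varphi$ and $\Lambda$ are the functions of
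Euler and von Mangoldt, and $q^-$ is the least prime factor of $q$, with
$1^-:=\infty$. Let $Y$ be a large integer, and put
\[
L:=\log Y,\qquad\lambda:=\log L,\qquad
\psi(x):=1+\log\frac{\log x}{\log2},\qquad\omega(q):=\frac{\varphi(q)}{q^2}.
\]
Mertens' estimates and the upper bound sieve \cite[Chs.~2, 3]{MV} give, for
$2\le z\le Y$,
\begin{gather}
\sum_{q\le Y,\ q^-\ge z}\frac1q\ll\frac{L}{\log z},\qquad
\sum_{q\le Y,\ q^-\ge z}1\ll\frac{Y}{\log z},\label{sieve}\\
\sum_{p<z}\frac{\log p}{p-1}\,(1+\psi(z)-\psi(p))^6\ll\log z .\label{mertens}
\end{gather}
Join $q$ to $qn\le Y$ when $n$ is a prime power, and give this edge the
weight $\kappa(q,qn):=\omega(q)\Lambda(n)/n$. Note that
\begin{equation}\label{kappa}
\omega(qn)\Lambda(n)\le\kappa(q,qn)\le2\omega(qn)\Lambda(n).
\end{equation}
For real functions on $\{1,\dots,Y\}$ put
$\langle f,g\rangle:=\sum\omega(q)f(q)g(q)$, $\|f\|_2^2:=\langle f,f\rangle$,
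\[
\E(f,g):=\sum_{qn\le Y}\kappa(q,qn)(f(q)-f(qn))(g(q)-g(qn))
=:\langle\mathcal Lf,g\rangle ,
\]
and $\E(f):=\E(f,f)$. Let $\E_p(f)$ be the part of $\E(f)$ with $n=p$.

For a root of unity $\zeta$ of order $q$, set $\delta_\zeta:=1/(qY)$, and set
$f^\flat(\zeta):=f(q)/q$ if $q\le Y$ and $f^\flat(\zeta):=0$ otherwise. For
finitely supported functions on the roots of unity define
\[
I(u,v):=\sum_\zeta u(\zeta)v(\zeta)\log\frac1{\delta_\zeta}
+\sum_{\zeta\ne\xi}u(\zeta)v(\xi)\log\frac1{|\zeta-\xi|}.
\]

\begin{lemma}\label{identity}
$|I(f^\flat,g^\flat)-\E(f,g)|\le2\langle|f|,|g|\rangle$.
\end{lemma}

\begin{proof}
Let $s(q):=\sum_{p\mid q}\log p/(p-1)$. The cyclotomic polynomials satisfy
$\log|\operatorname{disc}\Phi_q|=\varphi(q)(\log q-s(q))$. By \cite{Ap}, for
$q<q'$ we have
\begin{equation}\label{res}
\log|\operatorname{Res}(\Phi_q,\Phi_{q'})|=\varphi(q)\Lambda(q'/q),
\end{equation}
which is read as $0$ if $q\nmid q'$. Hence the two forms have the same
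off-diagonal coefficients. The coefficient of $f(q)g(q)$ in $I$ is
$\omega(q)(\log Y+s(q))$. In $\E$ it is
\[
\omega(q)\Big(\sum_{n\le Y/q}\frac{\Lambda(n)}n+\log q+s(q)\Big),
\]
because $\kappa(q/n,q)=\omega(q)\Lambda(n)$, with an extra factor $p/(p-1)$
when $n$ is the exact power of $p$ in $q$. Finally,
$|\log x-\sum_{n\le x}\Lambda(n)/n|\le2$.
\end{proof}

\begin{lemma}\label{test}
The function $b(q):=\psi(\min(q^-,Y))/\psi(Y)$ satisfies $b(1)=1$,
$1/\lambda\ll b\le1$, and
\[
\E(b)\ll L/\lambda,\qquad\|b\|_2^2\ll L/\lambda^2,\qquad
\textstyle\sum_{q\le Y}b(q)\ll Y/\lambda .
\]
\end{lemma}

\begin{proof}
Group the $q$ by the integer part $j\ll\lambda$ of $\psi(\min(q^-,Y))$. By
\eqref{sieve}, a group has $O(Ye^{-j})$ elements and $\omega$-mass
$O(Le^{-j})$. This gives the last two bounds. We have $b(qp^i)\ne b(q)$ only
if $p<q^-$. So by \eqref{mertens} the edges $(q,qn)$ with a given $q$
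contribute $O(\omega(q)e^j/\lambda^2)$ to $\E(b)$, and each group contributes
$O(L/\lambda^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,\textup{(i)}]
Let $G=\prod(z-\zeta)^{m(\zeta)}$ be a product of cyclotomic polynomials of
degree $D<M:=N+1$. We first show that $G$ has a nonzero multiple $P\in\Z[z]$
of degree at most $N$ with
\begin{equation}\label{siegel}
2(M-D)\log H(P)\le\sum_\zeta m(\zeta)^2\log\frac{2eM}{m(\zeta)}
+\sum_{\zeta\ne\xi}m(\zeta)m(\xi)\log\frac1{|\zeta-\xi|}
\end{equation}
(cf.\ \cite{BV2}). Let $B$ be the $D\times M$ integer matrix of reduction
modulo $G$. By Siegel's lemma \cite{BV1}, its kernel contains an integer
$P\neq0$ with $H(P)^{2(M-D)}\le\det BB^T$. The matrix $A$ with rows
$\big(\binom ki\zeta^{k-i}\big)_{0\le k<M}$, $0\le i<m(\zeta)$, equals $A_0B$.
Here $A_0$ is the confluent Vandermonde matrix formed by its first $D$
columns, and $|\det A_0|^2=\prod_{\zeta\ne\xi}|\zeta-\xi|^{m(\zeta)m(\xi)}$.
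With $m=m(\zeta)$, the squared length of a row of $A$ is at most
\[
\frac{M^{2i+1}}{(2i+1)\,i!^2}\le\frac{(2M)^{2i+1}}{(2i+1)!}
\le\Big(\frac{2M}{m}\Big)^{2i+1}e^{m}.
\]
Hadamard's inequality for $\det AA^*$ now gives \eqref{siegel}.

Let $x:=N/r$. If $x$ is bounded, take $P=(z-1)^r$. So let $x$ be large. If
$r\le\sqrt N/\log N$, then \eqref{siegel} with $G=(z-1)^r$ gives $H(P)<2$,
that is, $H(P)=1$. Otherwise $r\ge x/(4\log^2x)$. Put
$Y:=\lfloor x/(4\log^3x)\rfloor\le r/L$ and
$f(q):=q\lfloor rb(q)/q\rfloor$, and take $m=f^\flat$. Then $m(1)=r$,
$D\le rY\le N/2$ and $r/\lambda\ll f\le rb$. Hence
$\log(2eM/m(\zeta))\le\log(1/\delta_\zeta)+O(\lambda)$. Since $0\le rb-f\le Y$,
we have $\E(rb-f)\ll Y^2L^2\le r^2$. By Lemmas \ref{identity} and \ref{test},
the right side of \eqref{siegel} is at most
$\E(f)+O(\lambda\|f\|_2^2)\ll r^2L/\lambda\ll r^2\Theta(x)$.
\end{proof}

For part (ii) we need an equilibrium potential of the vertex $1$. Its
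construction rests on a Poincar\'e inequality.

\begin{lemma}\label{poincare}
For $3\le z\le Y$ and every $f$,
\[
\log z\sum_{q\le Y/z,\ q^-\ge z}\omega(q)f(q)^2\ll
\sum_{2\mid q}\omega(q)f(q)^2+\psi(z)^{1/2}\sum_{p<z}\psi(p)^{1/2}\E_p(f).
\]
In particular, $Lf(1)^2\ll\|f\|_2^2+\lambda\E(f)$.
\end{lemma}

\begin{proof}
Let $v$ run over the even squarefree integers below $z$. Then
$\sum\omega(v)\asymp\log z$ and
$\sum_v\omega(v)\sum_{p\mid v}\psi(p)^{-1/2}\ll\psi(z)^{1/2}\log z$. Walk from
$q$ to $qv$ by inserting the primes of $v$ in decreasing order. The step with
the prime $p$ goes from $qu$ to $qup$, where $u$ is the product of the prime
factors of $v$ that exceed $p$. Averaging over $v$ and using Cauchy--Schwarz,
we get
\[
f(q)^2\log z\ll\sum_v\omega(v)\Big(f(qv)^2
+\psi(z)^{1/2}\sum_{p\mid v}\psi(p)^{1/2}(f(qu)-f(qup))^2\Big).
\]
Multiply by $\omega(q)$ and sum over $q$. The products $qv$ and $qu$ determine
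their factors, which are coprime. For fixed $u$ and $p$, the sum of
$\omega(v)$ is at most
$\omega(u)p^{-1}\prod_{p'<p}(1+1/p')\ll\omega(u)(\log p)/p$. This proves the
first claim, and $z=Y$ gives the second.
\end{proof}

For each $j\ge10$ fix a set $\PP_j$ of $\lfloor2^{j/4}\rfloor$ primes in
$(2^j,2^{j+1})$, and let $\PP:=\bigcup\PP_j$. Then
$\sum_{p\in\PP}p^{-1/2}\log p<\infty$.

\begin{lemma}\label{green}
There is an absolute $\gamma\in(0,1/2)$ with the following property. For large
$Y$ there are $S\asymp L/\lambda$ and $g:\{1,\dots,Y\}\to[0,1]$, with $g(1)=1$
and $g=0$ at all multiples of primes in $\PP$, such that for every $B\ge0$
\begin{equation}\label{green1}
SB(1)-\frac LY\sum_\zeta B^\flat(\zeta)-C\|g\|_2\|B\|_2
\le I(g^\flat,B^\flat)\le SB(1),
\end{equation}
and
\begin{equation}\label{green2}
\|g\|_2^2+\frac LY\sum_\zeta g^\flat(\zeta)
+L\sum_{q>Y/\lambda^2}\omega(q)g(q)^2\ll L\lambda^{-1-\gamma}.
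\end{equation}
\end{lemma}

\begin{proof}
Put $e(q):=Lq/Y$, so that $\langle e,f\rangle=(L/Y)\sum f^\flat(\zeta)$. Call
$q$ free if it has no prime factor in $\PP$. Let $g$ minimize
$\E(g)+2\|g\|_2^2+2\langle e,g\rangle$ among nonnegative functions supported on
free $q$ with $g(1)=1$. Truncation shows that $g\le1$. The restriction of $b$
to free $q$ has energy at most $\E(b)+O(\|b\|_2^2)$, so the minimum is
$O(L/\lambda)$.

At free $q>1$ we have $\mathcal Lg+2g+e\ge0$, with equality where $g>0$. Also
$\mathcal Lg\le0$ wherever $g=0$. Thus $\mathcal Lg+2g\le0$ at all $q>1$. Put
$S:=(\mathcal Lg+2g)(1)$. Then
$S+L/Y=\E(g)+2\|g\|_2^2+\langle e,g\rangle$, so $S\asymp L/\lambda$ by Lemma
\ref{poincare}. The integers that are not free contribute to
$\langle\mathcal Lg,B\rangle$ the amount
\[
-\sum_n\frac{\Lambda(n)}n\sum_q\omega(q)g(q)B(qn)
\ge-\|g\|_2\|B\|_2\sum_n\Lambda(n)\sqrt{2/n},
\]
where $n$ runs over the powers of primes in $\PP$. Now \eqref{green1} follows
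from Lemma \ref{identity}.

To prove \eqref{green2}, let $y(q):=\psi(\min(q^-,e^{\sqrt L}))$,
$\chi:=y^{-2\gamma}$, and
\[
Q:=\sum\kappa(q,qn)\chi(qn)^2(g(q)-g(qn))^2+\|g\chi\|_2^2
+\langle e,g\chi^2\rangle .
\]
We have
$\langle\mathcal Lg+2g+e,g\chi^2\rangle=(S+L/Y)\chi(1)^2\ll L\lambda^{-1-4\gamma}$.
For real $g,g'$ and $0\le\chi\le\chi'$,
\[
(g-g')(g\chi^2-g'\chi'^2)\ge\tfrac12\chi'^2(g-g')^2-2g^2(\chi'-\chi)^2 .
\]
On an edge $(q,qp^i)$ the function $\chi$ changes only if $\psi(p)<y=y(q)$, and
then it increases by at most $2\gamma(1+y-\psi(p))^3y^{-1-2\gamma}$. Hence
\eqref{mertens} gives
\begin{equation}\label{agmon}
Q\ll L\lambda^{-1-4\gamma}
+\gamma^2\sum_q\omega(q)g(q)^2e^{y(q)}y(q)^{-2-4\gamma},
\end{equation}
with a constant independent of $\gamma$.

Let $j$ be an integer with $2\le j\le y(1)$, and define $z$ by $\psi(z)=j$. If
$q>Y/z$ and $q^-\ge z$, then $q/n\le Y/z$ for each prime power $n\mid q$. Using
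$\sum_{n\mid q}\Lambda(n)\gg L$ and \eqref{kappa}, we find that
\[
L\sum_{q>Y/z,\ q^-\ge z}\omega g^2\ll\E(g)
+\log z\sum_{q\le Y/z,\ q^-\ge z}\omega g^2 .
\]
Since $e^j\asymp\log z\le\sqrt L$, Lemma \ref{poincare} yields
\[
e^j\sum_{y(q)\ge j}\omega g^2\ll\sqrt L+\|g\chi\|_2^2
+j^{1/2}\sum_{\psi(p)<j}\psi(p)^{1/2}\E_p(g).
\]
Multiply by $j^{-2-4\gamma}$ and sum over $j$. The $q$ with $y(q)<2$ add
$O(\|g\chi\|_2^2)$. So the sum in \eqref{agmon} is
$O(\sqrt L+\|g\chi\|_2^2+\sum_p\psi(p)^{-4\gamma}\E_p(g))=O(\sqrt L+Q)$. For
small $\gamma$ we conclude that $Q\ll L\lambda^{-1-4\gamma}$. We have
$\chi^2\ge\lambda^{-2\gamma}$ where $y\le\sqrt\lambda$, and for the other $q$ we
use \eqref{sieve} and $g\le1$. This gives
$\|g\|_2^2+\langle e,g\rangle\ll L\lambda^{-1-2\gamma}$.

Finally, for $q>1$ the inequality $\mathcal Lg(q)\le0$ shows that $g(q)^2$ is at
most the $\kappa$-weighted mean of $g^2$ over the neighbors of $q$. The total
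weight at $q>Y/\lambda^2$ is $\gg L\omega(q)$. A vertex $q'$ is joined to its
multiples above $Y/\lambda^2$ by total weight $O(\omega(q')\log\lambda)$, and
to its divisors above $Y/\lambda^2$ by total weight $O(\lambda^2\omega(q'))$.
Hence $\Sigma:=\sum_{q>Y/\lambda^2}\omega g^2$ satisfies
$L\Sigma\ll\|g\|_2^2\log\lambda+\lambda^2\Sigma$, and \eqref{green2} follows.
\end{proof}

Next we extend the energy to all nonzero algebraic numbers $x\in\C$. Write
$\alpha(x):=|\log|x||$ and $\theta(x):=\arg x$, and let $\hgt(x)$ be the absolute
logarithmic Weil height. For $\tau\ge0$ put
\begin{align*}
\Psi(\tau,\theta)&:=\tfrac12\log(2\cosh\tau-2\cos\theta)
=\tfrac\tau2+\log|1-e^{-\tau+i\theta}|,\\
K(x,y;\tau)&:=\Psi\big(\alpha(x)+\alpha(y)+\tau,\ \theta(x)-\theta(y)\big)
+\hgt(x)+\hgt(y).
\end{align*}
Note that $\Psi(\tau,\theta)\ge\log\tau$. The function $e^{2K}$ is a power series
in $\tau$ with nonnegative coefficients, so $K$ is increasing and convex in
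$\log\tau$. It does not change when $x$ and $y$ are multiplied by the same root
of unity, and
\begin{equation}\label{distr}
\sum_{\eta^n=1}K(\eta x,y;\tau)=K(x^n,y^n;n\tau).
\end{equation}
If $G\ge0$ is finitely supported, invariant under simultaneous Galois
conjugation, and zero on the diagonal, then
\begin{equation}\label{positive}
\sum_{x,y}G(x,y)K(x,y;\tau(x,y))\ge0\qquad\text{for any }\tau(x,y)\ge0 .
\end{equation}
To see this, apply the product formula to $(x-y)^2/(xy)$. Half the logarithm
of its modulus is at most $\Psi(\alpha(x)+\alpha(y),\theta(x)-\theta(y))$ at a
complex embedding, and at most $(|\log|x|_v|+|\log|y|_v|)/2$ at a finite place
$v$. So the finite places contribute at most $\hgt(x)+\hgt(y)$.

A \emph{divisor} is a finitely supported, Galois invariant function $v\ge0$ on
the nonzero algebraic numbers. A \emph{scale} is any positive function
$\varrho$ on them. We set $d(v):=\sum v(x)$, $\mu(v):=\sum v(x)\hgt(x)$, and
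\begin{gather*}
E_\varrho(v):=-\sum_{x,y}v(x)v(y)K(x,y;\varrho(x)+\varrho(y)),\qquad
J_\varrho(v):=\sum v\Big(\hgt+\frac{\alpha+\varrho}2\Big),\\
\hat v_\varrho:=\Big(j^{-1/2}\sum_xv(x)
e^{-j(\alpha(x)+\varrho(x))+ij\theta(x)}\Big)_{j\ge1}\in\ell^2 .
\end{gather*}
Expanding $\Psi$ in a Fourier series gives
\begin{equation}\label{bilinear}
\sum_{x,y}u(x)v(y)K(x,y;\varrho(x)+\varrho'(y))
=d(u)J_{\varrho'}(v)+d(v)J_\varrho(u)
-\operatorname{Re}(\hat u_\varrho,\hat v_{\varrho'}).
\end{equation}
Since $\sum v\alpha\le2\mu(v)$, it follows that
\begin{equation}\label{hodge}
E_\varrho(v)\le\|\hat v_\varrho\|^2\le
E_\varrho(v)+d(v)\Big(4\mu(v)+\sum v\varrho\Big).
\end{equation}

Let $P\in\V(N,r)$ be primitive with $P(0)\ne0$. Let $h:=\log\|P\|$, and let
$m(x)$ be the multiplicity of $x$ as a zero of $P$. Then $m$ is a divisor with
$d(m)\le N$. Moreover $\mu(m)$ is the logarithmic Mahler measure of $P$, so
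$0\le\mu(m)\le h$.

\begin{lemma}\label{scale}
There is a positive function $\rho$ on $\R/2\pi\Z$, whose maximum and Lipschitz
constant are $O(1)$, with the following properties. We write
$\rho(x):=\rho(\theta(x))$.

\textup{(a)} $\int\rho\ll h/N$, and
$n^{-4}\rho(\theta)\le\rho(n\theta)\le n^4\rho(\theta)$ for all $n\ge1$.

\textup{(b)} $\sum m(x)\rho(x)\ll h$ and $\sum_{|x|=1}m(x)^2\ll Nh$.

\textup{(c)} For all $\theta$ and $0<\sigma\le1$,
\[
\sum_xm(x)\big[\Psi(\alpha(x)+\sigma\rho(x),\theta(x)-\theta)+\hgt(x)\big]
\ge-CN\rho(\theta)\log(2/\sigma).
\]
\end{lemma}

\begin{proof}
The function
$\ell(\theta):=\min_\phi\big((h-\log|P(e^{i\phi})|)/N+|\theta-\phi|\big)$ is
$1$-Lipschitz. It satisfies $0\le\ell\le\pi$, $\ell(0)>0$ and
$\int\ell\le2\pi h/N$. Define
\[
\rho(\theta):=\sum_{a,b\ge1}(ab)^{-4}\sum_{j=1}^b
\ell\Big(\frac{a\theta+2\pi j}b\Big)\ge\ell(\theta).
\]
The bounds on its size, Lipschitz constant and integral are immediate. The term
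$(a,b)$ of $\rho(n\theta)$ is $n^4$ times the term $(an,b)$ of $\rho(\theta)$.
The term $(a,b)$ of $\rho(\theta)$ is at most $n^4$ times the term $(a,bn)$ of
$\rho(n\theta)$. This proves (a).

Let $\zeta=e^{i\theta}$ and $s\ge\rho(\theta)$. We claim that
\begin{equation}\label{local}
\sum_{|x-\zeta|\le s}m(x)\ll Ns,\qquad
-\log|P(\zeta)|\le15Ns+\sum_xm(x)\log^+\frac s{|x-\zeta|}.
\end{equation}
Choose $z_0\in\T$ with $|z_0-\zeta|\le s$ and $h-\log|P(z_0)|\le Ns$. In the disk
$|z-z_0|<4s$ the function $h+4Ns-\log|P|$ is nonnegative, and it is at most
$5Ns$ at $z_0$. It is the sum of a nonnegative harmonic function and of
$\sum m(x)\mathcal G(\cdot,x)$, where $\mathcal G$ is the Green function of the
disk. If $|x-z_0|\le2s$, then $\mathcal G(z_0,x)\ge\log2$ and
$\mathcal G(\zeta,x)\le\log^+(s/|x-\zeta|)+3\log2$. By Harnack's inequality, each
remaining term is at most three times as large at $\zeta$ as at $z_0$. This gives
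\eqref{local}.

The zeros with $\alpha(x)\ge\rho(x)$ contribute at most $2h$ to $\sum m\rho$. Any
other zero lies within $O(\rho(\theta))$ of $e^{i\theta}$ for all $\theta$ in an
interval of length $\gg\rho(x)$. So by \eqref{local} these zeros contribute
$O(N\int\rho)=O(h)$. Since $m(x)\ll N\rho(x)$ on $\T$, (b) follows.

In (c) we may assume $P(\zeta)\ne0$, by continuity. We have
$\Psi(\alpha(x),\theta(x)-\theta)=\log|x-\zeta|-\frac12\log|x|$, and the extreme
coefficients of $P$ are at most $e^{\mu(m)}$ in modulus. So for $\sigma=0$ the
sum in (c) is at least $\log|P(\zeta)|$. Each term increases with $\sigma$. Let
$s=\rho(\theta)$. If $|x-\zeta|/s$ is below a small constant, then
$\rho(x)\ge s/2$, and the bracket increases by at least
$\log(\sigma s/|x-\zeta|)-O(1)$. Now (c) follows from \eqref{local}.
\end{proof}

\emph{From here to the end of the proof of Theorem \ref{main}\,\textup{(ii)} we
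suppose that}
\begin{equation}\label{counter}
Nh<c\,r^2\Theta(N/r)
\end{equation}
\emph{for some $P\in\V(N,r)$, where $c$ is small.} For the given $N$ we choose
such a pair $(P,r)$ with $r$ maximal. We may take $P$ primitive with $P(0)\ne0$.
Lemma \ref{scale}(b) gives $r^2\ll Nh$, so $N/r\to\infty$ as $c\to0$. The symbol
$o(1)$ refers to this limit. Put
\[
Y:=\Big\lceil\frac N{\varepsilon r}\log\log\frac Nr\Big\rceil,\qquad
X:=\frac{r^2L}\lambda,\qquad t:=rg^\flat,\qquad\nu(v):=\sum v\rho,
\]
with $g$ from Lemma \ref{green}. Here $\varepsilon$ is a small absolute constant,
fixed in Lemma \ref{initial}. Then $Nh\ll cX$, $rY\asymp\lambda N$ and
$rNL/Y\le2\varepsilon X$. By \eqref{green2} and Cauchy--Schwarz,
\begin{equation}\label{tsmall}
d(t)\ll N\lambda^{-\gamma},\qquad\sum t(\zeta)^2\ll X\lambda^{-\gamma},\qquad
N\sum t(\zeta)\delta_\zeta\ll X\lambda^{-1/2}.
\end{equation}
Hence \eqref{hodge} gives
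\begin{equation}\label{that}
\|\hat u_\delta\|^2\le I(u,u)+O(X\lambda^{-1/2})\qquad\text{for divisors }u\le t .
\end{equation}
The interaction of $t$ with the noncyclotomic part of a divisor is measured by
\[
f_\varrho(x):=\sum_\zeta t(\zeta)K(x,\zeta;\varrho(x)),\qquad
F_\varrho(v):=\sum_{x\text{ not a root of unity}}v(x)f_\varrho(x).
\]
The number $F_\varrho(v)$ increases with $\varrho$, and it is nonnegative by
\eqref{positive}.

\begin{lemma}\label{vander}
Let $Z\ge Y$ be an integer, and let the divisor $v$ vanish at all roots of unity
of order at most $2Z$. Then for any scale $\varrho$,
\[
\sum vf_\varrho\ll r\Big(d(v)\frac{\log Z}Z
+Z\mu(v)+Z\sum v\varrho\Big).
\]
\end{lemma}

\begin{proof}
The polynomial $T(z):=\prod_{0\le i<j<2Z}(z^{j-i}-1)$ has degree at most $2Z^3$.
On $\T$ we have $|T(z)|=|\det(z^{ij})|\le(2Z)^Z$. Its multiplicity at a root of
unity $\zeta$ of order $q\le Z$ is the number of pairs with $i\equiv j\pmod q$,
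which is at least $2Z^2/q-Z\ge Z^2t(\zeta)/r$. By \eqref{positive} we may replace
$Z^2t/r$ by the divisor of $T$. The second formula for $\Psi$ and the maximum
principle then give
$(Z^2/r)\sum vf_\varrho\le d(v)\log\|T\|+J_\varrho(v)\deg T$.
\end{proof}

\begin{lemma}\label{initial}
If $\varepsilon$ is small enough and $\sigma=\lambda^{-2}$, then
$F_{\sigma\rho}(m)\gg X$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{trho}
N\nu(t)\ll X\lambda^{-\gamma/2}.
\end{equation}
Write $t=t_1+t_2$, where $t_1$ carries the orders $q\le Y/\lambda^2$. The arcs of
length $\delta'_\zeta:=\lambda^2\delta_\zeta$ centered at these roots of unity are
disjoint, and the integral of $\rho$ over such an arc is
$\gg\rho(\zeta)\min(\rho(\zeta),\delta'_\zeta)$. Where
$\rho(\zeta)\ge\delta_\zeta'$ we use $t(\zeta)\le rY\delta_\zeta$, and elsewhere
we use Cauchy--Schwarz. This gives
\[
\nu(t_1)\ll\frac{rY}{\lambda^2}\int\rho+\Big(\sum t^2\int\rho\Big)^{1/2}
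\ll\frac{X}{N}\lambda^{-\gamma/2}.
\]
For $t_2$, the off-diagonal part of $I(t_2,t_2)$ is nonpositive, so
$I(t_2,t_2)\le2L\sum t_2^2\ll X\lambda^{-\gamma}$ by \eqref{green2}. As $\rho$ is
positive and Lipschitz, its Poisson integral $\tilde\rho$ satisfies
$\rho(\zeta)\ll\tilde\rho(e^{-\delta_\zeta}\zeta)+\delta_\zeta$, and its Fourier
coefficients $\rho_j$ satisfy
\[
\sum|j||\rho_j|^2\ll\iint\frac{|\rho(\theta)-\rho(\phi)|^2}
{|e^{i\theta}-e^{i\phi}|^2}
\ll\iint\min\Big(1,\frac{\rho(\theta)^2}{|e^{i\theta}-e^{i\phi}|^2}\Big)
\ll\int\rho .
\]
Expanding $\tilde\rho$, we obtain
$\nu(t_2)\ll d(t)h/N+\|(\hat t_2)_\delta\|\sqrt{h/N}+\sum t\delta$. Now
\eqref{tsmall} and \eqref{that} give \eqref{trho}. By Lemma \ref{scale}(c) it
follows that
\begin{equation}\label{total}
\sum_{\text{all }x}m(x)f_{\sigma\rho}(x)\ge-CN\nu(t)\log\lambda=-o(X).
\end{equation}

It remains to show that the roots of unity $\xi$ make a large negative
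contribution to \eqref{total}. Those of order above $2Y$ contribute at most
$O(rNL/Y+rY\sigma h)$, by Lemma \ref{vander}. Let $\xi$ have order at most $2Y$,
and put $\tau:=\sigma\rho(\xi)\le1$. For $\zeta\ne\xi$ in the support of $t$ we
have $|\zeta-\xi|\ge2\delta_\zeta$ and $t(\zeta)\le rY\delta_\zeta$. The arcs of
length $\delta_\zeta$ centered at these $\zeta$ are disjoint. Therefore
\[
\sum_{\zeta\ne\xi}t(\zeta)\big(K(\xi,\zeta;\tau)-\log|\zeta-\xi|\big)
\le rY\int_\T\log\Big(1+\frac{8\tau^2}{|z-\xi|^2}\Big)|dz|\ll rY\tau .
\]
Also $t(\xi)K(\xi,\xi;\tau)\le t(\xi)\log2\tau\le t(\xi)\log\delta_\xi+2rY\tau$.
These errors add up to $O(rY\sigma h)=o(X)$. If $\xi$ has order $q\in(Y,2Y]$, then
$\sum_\zeta t(\zeta)\log|\zeta-\xi|$ has mean at most $2r(\log q)/q$ over the
conjugates of $\xi$, by \eqref{res}. So these orders contribute at most
$O(rNL/Y)$.

What is left is $-rI(g^\flat,B^\flat)$, where $B^\flat$ is the restriction of $m$
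to the orders $q\le Y$. We have $B(1)\ge r$, $\sum B^\flat\le N$ and
$\|B\|_2^2\ll Nh$. Thus \eqref{green1}, \eqref{green2} and \eqref{total} give
\[
F_{\sigma\rho}(m)\ge r^2S-CrNL/Y-o(X)\ge r^2S-2C\varepsilon X-o(X).
\]
Neither $C$ nor the constants in $r^2S\asymp X$ depend on $\varepsilon$.
\end{proof}

We also need to control the value at $1$ of a divisor and of its images under
power maps. Put $\pi_p:=j^{-3}/|\PP_j|$ for $p\in\PP_j$, and
\[
R(v):=\sum_{s\ge0}\ \sum_{p_1,\dots,p_s\in\PP}\pi_{p_1}\cdots\pi_{p_s}
\sum_{\zeta^{p_1\cdots p_s}=1}v(\zeta)^2\ \ge v(1)^2 .
\]
We say that $v$ has \emph{type} $(A,d,\mu)$ if, for some $\sigma_0>0$,
\[
d(v)\le d,\qquad\mu(v)\le\mu,\qquad
\max\Big(d\mu,\ \frac L\lambda R(v),\ E_{\sigma_0\rho}(v),\
d\sigma_0\nu(v)\Big)\le A .
\]

\begin{lemma}\label{type}
\textup{(a)} For an absolute $C_0\ge1$, the divisor $m$ has type $(C_0X,N,\mu)$
whenever $h\le\mu\le C_0X/N$.

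\textup{(b)} Let $\Delta:=\lambda^{\gamma/4}$, and let $v$ have type $(A,d,\mu)$
with $X\le A\le\Delta X$ and $N/\Delta\le d\le\Delta N$. If $d\sigma\nu(v)\le A$,
then $F_{\sigma\rho}(v)\ll\sqrt{XA}$.
\end{lemma}

\begin{proof}
(a) Take $\sigma_0=1$. Lemma \ref{scale} gives $E_\rho(m)\ll N\nu(m)\ll Nh$, so it
suffices to show that $R(m)\ll r^2$. Define $P_u\in\Z[z]$ by
$P_u(z^u)=\prod_{\eta^u=1}P(\eta z)$. It has the same degree as $P$, satisfies
$\log\|P_u\|\le uh$, and vanishes at $1$ to order $r_u:=\sum_{\eta^u=1}m(\eta)$. If
$r_u>r$, then the maximality of $r$ in \eqref{counter} gives
$r_u^2\Theta(N/r_u)\le ur^2\Theta(N/r)$. By \eqref{slow}, we get
$r_u^2\ll r^2u\log2u$ in all cases. The sum of $m(\zeta)^2$ over the roots of exact
order $u$ is at most $r_u^2/\varphi(u)$, and $u/\varphi(u)\ll1$ if all prime factors
of $u$ lie in $\PP$. So the inner sum in $R(m)$ is
$O(2^sr^2\log(2p_1\cdots p_s))$. The claim follows, since $\sum\pi_p<1/4$ and
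$\sum\pi_p\log p<\infty$.

(b) Let $\varrho:=\max(\sigma,\sigma_0)\rho$. Then $J_\varrho(v)\ll A/d$, and
$\|\hat v_\varrho\|^2\ll A$ by \eqref{hodge}. Also $\|\hat t_\delta\|^2\ll X$ by
\eqref{that} and \eqref{green1}. Let $v_0$ be the restriction of $v$ to the roots
of unity. By \eqref{bilinear} and the monotonicity of $K$,
\[
F_{\sigma\rho}(v)\le\|\hat t_\delta\|\,\|\hat v_\varrho\|
+d(t)J_\varrho(v)+d(v)J_\delta(t)+I(t,v_0).
\]
The two middle terms are $O(X)$ by \eqref{tsmall}. The orders above $Y$ make a
nonpositive contribution to the last term. So \eqref{green1} gives
$I(t,v_0)\le rSv(1)\ll\sqrt{XA}$.
\end{proof}

The next lemma is the main step. It moves a divisor to $p$th powers and to $p$th
roots, at little cost in energy. Roughly speaking, the interaction with $t$ is
logarithmically convex under these two moves.

\begin{lemma}\label{step}
Let $k=2^j$ be large, $n:=|\PP_j|$ and $\Gamma:=(\log k)^4$. Let $v$ have type
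$(A,d,\mu)$ with $k^2d\mu\le A$, let $F:=F_{\sigma\rho}(v)>0$, and put
$\sigma':=k^{13}\sigma$. Then there are $\beta>0$ with $1/n\le\beta^2\le4k$, and
divisors $v^+$ and $v^-$ of respective types
\[
(\Gamma A,\ 4d/\beta,\ 8k\mu/\beta),\qquad(\Gamma A,\ 4\beta d,\ 8\beta\mu/k),
\]
such that $\nu(v^\pm)\le k^{20}\nu(v)$, and $F^\pm:=F_{\sigma'\rho}(v^\pm)$ satisfy
\begin{equation}\label{convex}
F^+\ge\frac{\beta F}\Gamma,\qquad F^-\ge\frac{F^2}{\Gamma F^+}-\frac{F^+}n .
\end{equation}
If $F^+\le k^{1/100}F$, then for all integers $1\le s\le k^{1/10}$,
\begin{equation}\label{deep}
F\ll k^{-s/3}\,r\big(d(v^+)L/Y+Y\mu(v^+)+Y\sigma'\nu(v^+)\big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof $p$ and $p'$ run over $\PP_j$, and $M:=\prod p$. For a scale
$\varrho$ and $D\mid M$, put $\varrho_D(x):=\varrho(x^D)/D$.

\emph{Construction.} For each $y$, list the numbers $v(x)$ over all pairs $(p,x)$
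with $x^p=y$. The list has at most $2kn$ entries, and we pad it with zeros to length
$2^{i_0}\le4kn$. For $0\le i\le i_0$ let $\tau_i(y)$ be the mean of its $2^i$ largest
entries, and let $\tau_{i_0+1}:=0$. For an index $i\le i_0$ to be chosen, put
$\beta:=(2^i/n)^{1/2}$ and define the divisors
\begin{gather*}
v_p(x):=\big(\min(v(x),\tau_i(x^p))-\tau_{i+1}(x^p)\big)_+,\qquad
z(y):=\Big(\frac1n\sum_p\sum_{x^p=y}v_p(x)^2\Big)^{1/2},\\
v_D(x):=z(x^D)\prod_{p\mid D}\frac{v_p(x^{D/p})}{z(x^D)},\qquad
v^+:=2\beta\tau_i,\qquad v^-:=\frac1{n^2}\sum_{p\ne p'}v_{pp'},
\end{gather*}
where $0/0:=0$. Above each $y$, at most $2^{i+1}$ of the numbers $v_p(x)$ are
nonzero, and none exceeds $\tau_i(y)$. Hence
\[
z(y)\le v^+(y)\le\frac2{\beta n}\sum_p\sum_{x^p=y}v(x),\qquad
\frac1n\sum_p\sum_{x^p=y}v_p(x)\le\sqrt2\,\beta z(y).
\]
A $D$th root of $y$ corresponds bijectively to a choice of a $p$th root for each
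$p\mid D$. Summing over ordered $s$-tuples of distinct primes with product $D$, we
therefore get
\begin{equation}\label{mass}
n^{-s}\sum_{(p_1,\dots,p_s)}\ \sum_{x^D=y}v_D(x)\le(\sqrt2\,\beta)^sz(y).
\end{equation}
Together with $\hgt(x^D)=D\hgt(x)$ and Lemma \ref{scale}(a), these inequalities give
the stated bounds for $d(v^\pm)$, $\mu(v^\pm)$ and $\nu(v^\pm)$.

Let $\bar v(y):=(n^{-1}\sum_p\sum_{x^p=y}v(x)^2)^{1/2}$. Then $R(\bar v)\le j^3R(v)$
by the definition of $R$, and $v^+\le2\bar v$. For every $u\ge1$,
\[
\sum_{x^u=1}v^-(x)^2\le\frac1{n^2}\sum_{p\ne p'}\ \sum_{x^{upp'}=1}v_{pp'}(x)^2
\le\sum_{y^u=1}z(y)^2 .
\]
As $z\le\bar v$, we obtain $R(v^\pm)\le4j^3R(v)\le\Gamma R(v)$.

\emph{Energy.} Let $\sigma_0$ be as in the type of $v$, and put
$\varrho:=k^{-50}\sigma_0\rho$. The energy $E_{s\rho}(v)$ is decreasing and concave in
$\log s$. It is at most $A$ at $s=\sigma_0$, and at least $-6A$ at $s=2\sigma_0$ by
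\eqref{hodge}. Since $\varrho_p\ge k^{-56}\sigma_0\rho$, it follows that
$E_{\varrho_p}(v)\le CA\log k$.

For a finitely supported function $U$ with values in a Euclidean space, put
\[
\mathbf E(U):=-\frac1M\sum_{\xi,\xi'}U(\xi)\cdot U(\xi')\,
K(\xi,\xi';\varrho_M(\xi)+\varrho_M(\xi')).
\]
By \eqref{distr}, if $u$ is a divisor, $D\mid M$ and
$U(\xi)=(u(\eta\xi^{M/D}))_{\eta^D=1}$, then $\mathbf E(U)=E_{\varrho_D}(u)$. Thus
\[
V(\xi):=\big(n^{-1/2}v(\eta\xi^{M/p})\big)_{p,\ \eta^p=1}
\]
satisfies $\mathbf E(V)\le CA\log k$ and $|V(\xi)|=\bar v(\xi^M)$. Define $V_*$ in
the same way with $v_p$ in place of $v$. Let $U$ be one of the two functions
\[
v^+(\xi^M),\qquad
\big(n^{-1}v_{pp'}(\eta\xi^{M/pp'})\big)_{p\ne p',\ \eta^{pp'}=1}.
\]
The second consists of some of the coordinates of $V_*\otimes V_*/|V_*|$. As functions
of $V$, the numbers $\tau_i$ and $\tau_{i+1}$ are $\beta^{-1}$-Lipschitz, and $V_*$ has
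at most $2n\beta^2$ nonzero coordinates. So $V_*$ is an $O(1)$-Lipschitz function of
$V$. In both cases, then, $U$ is a positively homogeneous $O(1)$-Lipschitz function of
$V$, and $|U|\le2|V|$.

Append to $U$ the coordinate $(9|V|^2-|U|^2)^{1/2}$, which equals $u(\xi^M)$ for a
divisor $u\le3\bar v$. The resulting vector $W$ has $|W|=3|V|$, and $W/|W|$ is an
$O(1)$-Lipschitz function of $V/|V|$. Hence, for an absolute $C_1\ge9$,
\[
|W(\xi)||W(\xi')|-W(\xi)\cdot W(\xi')\le
C_1\big(|V(\xi)||V(\xi')|-V(\xi)\cdot V(\xi')\big).
\]
Both sides are Galois invariant and vanish on the diagonal. So \eqref{positive} gives
$\mathbf E(W)-\mathbf E(|W|)\le C_1(\mathbf E(V)-\mathbf E(|V|))$, that is,
\[
\mathbf E(U)\le C_1\mathbf E(V)-(C_1-9)E_\varrho(\bar v)-E_\varrho(u).
\]
By \eqref{hodge}, the last two energies are at least $-C(nkd\mu+A)\ge-2CA$. Thus
$\mathbf E(U)\le CA\log k$.

We take $k^{-40}\sigma_0$ as the new value of $\sigma_0$. The scale
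$k^{-40}\sigma_0\rho$ dominates $\varrho$ and every $\varrho_{pp'}$. At this scale, the
energy of $v^+$ and the sum $n^{-2}\sum_{p\ne p'}E(v_{pp'})$ are therefore at most
$CA\log k$. By \eqref{hodge} and the convexity of the squared norm, the energy of $v^-$
exceeds that sum by at most
$n^2d(v^-)(4\mu(v^-)+k^{-40}\sigma_0\nu(v^-))\ll A$. The remaining conditions follow
from the bounds for $d,\mu,\nu$, so $v^\pm$ have the stated types for every $i$.

\emph{Interaction with $t$.} Now let $\varrho:=(2k)^5\sigma\rho$. Then
$\varrho_p\ge\sigma\rho$, while $\varrho$ and $\varrho_{pp'}$ are at most $\sigma'\rho$.
The linear functional $\mathcal F:=F_{\varrho_M}$ is nonnegative on divisors. The orders
in the support of $t$ are prime to $M$, so $\zeta\mapsto\zeta^p$ permutes this support
and preserves $t$. By \eqref{distr},
\begin{equation}\label{lift}
F_{\varrho_D}(u)=\mathcal F\big(u(\xi^{M/D})\big),\qquad D\mid M .
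\end{equation}
Put $a_p(\xi):=v_p(\xi^{M/p})$, $\bar a:=n^{-1}\sum a_p$ and $\tilde z(\xi):=z(\xi^M)$.
Then $\bar a^2\le n^{-1}\sum a_p^2\le\tilde z^2$ and $\mathcal F(\tilde z)\le F^+$. For
each $p$, the sum of $v_p$ over all indices $i$ is $v$. So we can choose $i$ with
\[
F_1:=\mathcal F(\bar a)\ge F/(i_0+1)\gg F/\log k .
\]
Since $2\beta\bar a\le v^+(\xi^M)$, we have $F^+\ge2\beta F_1$. By \eqref{lift} and
Cauchy--Schwarz,
\[
F^-\ge\mathcal F\Big(\frac1{n^2\tilde z}\sum_{p\ne p'}a_pa_{p'}\Big)
\ge\mathcal F\Big(\frac{\bar a^2}{\tilde z}\Big)-\frac{\mathcal F(\tilde z)}n
\ge\frac{F_1^2}{F^+}-\frac{F^+}n .
\]
This proves \eqref{convex}.

Finally, suppose that $F^+\le k^{1/100}F$, so that $\sqrt2\,\beta\le k^{1/50}$. Put
$\epsilon_1:=k^{-1/90}$. The points with $\bar a<\epsilon_1\tilde z$ contribute at most
$\epsilon_1F^+\le F_1/2$ to $F_1$. At every other point, Cauchy--Schwarz shows that
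$a_p\ge\epsilon_1\tilde z/2$ for at least $\epsilon_1^2n/4\ge2s$ primes $p$. So by
\eqref{lift},
\[
n^{-s}\sum_{(p_1,\dots,p_s)}F_{\varrho_D}(v_D)\ge
\Big(\frac{\epsilon_1^3}{16}\Big)^s\frac{F_1}2\ge k^{-s/20}F .
\]
Bound each term on the left by Lemma \ref{vander} with $Z=\lceil Yk^{s/2}\rceil$. Then
use \eqref{mass}, $z\le v^+$ and $D\ge k^s$. This gives \eqref{deep}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,\textup{(ii)}]
A \emph{state} consists of a divisor $v$ of type $(A,d,\mu)$ and a number $\sigma$ with
$F:=F_{\sigma\rho}(v)>0$. Put
\[
a:=\log\frac A{d\mu},\qquad f:=\log\frac F{\sqrt{XA}},\qquad
\Omega:=f+\frac a{1000}-\sqrt a .
\]
Fix a large absolute $a_0$, and then take $c$ small. Let $a_*:=(\log\lambda)^{1/3}$. By
Lemmas \ref{initial} and \ref{type}(a), we can start from the state with $v=m$,
$\sigma=\lambda^{-2}$, $A=C_0X$, $d=N$ and $a=a_0$. It has $\Omega\ge a_0/2000$.

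We shall apply Lemma \ref{step} at most $a_*+1$ times, always with $k\le e^{a_*}$. The
numbers $A,d,\mu,\sigma$ and our upper bound for $\nu(v)$ then change by factors of at
most $e^{O(a_*^2)}=\lambda^{o(1)}$. Lemma \ref{type}(b) therefore gives $f\le C$ for every
state that we meet. In particular, $\Omega\ge a_0/2000$ forces $a\ge a_0/4$.

Consider such a state with $\Omega\ge a_0/2000$ and $a\le a_*$. Apply Lemma \ref{step}
with $e^{a/8}\le k<2e^{a/8}$. The new values of $a$ are
\[
a^\pm=a\mp u+O(\log a),\qquad
u:=\log(k/\beta^2)\in\big[-\log4,\ \tfrac54\log k\big].
\]
We claim that $\Omega^+\ge\Omega+1$ or $\Omega^-\ge\Omega+1$. Suppose that the first
inequality fails. Then $f^+\le f+u/1000+O(\sqrt a)$, so $F^+\le k^{1/100}F$. Now
\eqref{convex} gives $\beta\le\Gamma k^{1/100}$, whence $u\ge a/16$. It also gives
$F^-\ge F^2/(2\Gamma F^+)$. Therefore
\[
\Omega^++\Omega^--2\Omega\ge2\sqrt a-\sqrt{a-u}-\sqrt{a+u}-O(\log a)\ge2,
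\]
because the combination of square roots is $\gg\sqrt a$. This proves the claim.

We pass to the better state, and repeat as long as $a\le a_*$. Throughout we have
$a\le2a_*$ and $\Omega\le C+a_*/500$. So after fewer than $a_*$ steps we reach a state
with $a_*<a\le2a_*$ and $\Omega\ge0$. For this state,
\[
F\ge e^{-a/1000}\sqrt{XA}\ge X\lambda^{-o(1)}.
\]
Apply Lemma \ref{step} once more, with $e^{a/8}\le k<2e^{a/8}$. Lemma \ref{type}(b) gives
$F^+\ll\sqrt{\Gamma XA}$, so $F^+\le k^{1/100}F$. Then \eqref{deep} with
$s=\lceil\log\lambda\rceil\le k^{1/10}$ yields
$F\le k^{-s/3}\lambda^{1+o(1)}X\le X/\lambda$. This contradiction shows that
\eqref{counter} is impossible for small $c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exact}]
By Descartes' rule, every $P\in\V(N,r)$ has at least $r+1$ nonzero coefficients, so
$\|P\|\ge\sqrt{r+1}$. With Theorem \ref{main}(ii) this gives the first lower bound. The
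matching upper bound follows from \eqref{norms} and Theorem \ref{main}(i), applied with
$\min(N,r^3)$ in place of $N$. In the range of the second statement, \eqref{slow} shows
that $r^2\Theta(N/r)/N$ exceeds a large multiple of $\log(N+1)$. So that statement follows
from Theorem \ref{main} and \eqref{norms}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mult}]
Let $r_0$ be the square root in the first statement. Then
$\Theta(N/r_0)\asymp\Theta(N/\log H)$, so $r_0^2\Theta(N/r_0)\asymp N\log H$. If
$P\in\V(N,r)$ and $H(P)\le H$, then $\|P\|\le H^2$, and Theorem \ref{main}(ii) with
\eqref{slow} gives $r\ll r_0$. Theorem \ref{main}(i) with \eqref{slow} provides such a $P$
whenever $r/r_0$ is below a small constant, and $z-1$ serves for $r=1$. Likewise, if
$r^2\Theta(N)/N$ is below a small constant, then Theorem \ref{main}(i) gives $H(P)<2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cap}]
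Probability measures on $\T$ have nonnegative logarithmic energy, so
$\log\capa(\T,w)\le(2/n)\log\|G\|$. Corollary \ref{exact} with $n\to\infty$ gives the upper
bound.

For the lower bound, fix $w=|G|^{1/n}$ and let $M:=kn+1$ with $k\to\infty$. Consider the
lattice spanned by the coefficient vectors of $z^iG^k$, $0\le i<M$. Its Gram determinant
$D$ is the Toeplitz determinant of $|G|^{2k}$. By Heine's formula and the convergence of
weighted Fekete products to the weighted capacity \cite[Theorem III.1.3]{ST},
\[
\log D\le\max_{z_1,\dots,z_M\in\T}\log\prod_{i<j}
\big(|z_i-z_j|w(z_i)w(z_j)\big)^2=M^2(\log\capa(\T,w)+o(1)).
\]
By Minkowski's theorem the lattice contains a nonzero $P$ of Euclidean norm at most
$\sqrt M\,D^{1/(2M)}$. Then $P\in\V(2kn,\vartheta kn)$ and
$\log\|P\|\le\frac M2(\log\capa(\T,w)+o(1))$. Theorem \ref{main}(ii) completes the proof.
\end{proof}

\end{document}
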